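\documentclass[letterpaper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem*{remark*}{Remark}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ba}{{\boldsymbol{a}}}
\newcommand{\bb}{{\boldsymbol{b}}}
\newcommand{\bm}{{\boldsymbol{m}}}
\newcommand{\bn}{{\boldsymbol{n}}}
\newcommand{\bu}{{\boldsymbol{u}}}
\newcommand{\bv}{{\boldsymbol{v}}}
\newcommand{\bx}{{\boldsymbol{x}}}
\newcommand{\by}{{\boldsymbol{y}}}
\newcommand{\0}{{\boldsymbol{0}}}
\newcommand{\bgamma}{{\boldsymbol{\gamma}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dist}{dist}

\title[Khintchine's theorem without monotonicity]{Khintchine's theorem without monotonicity on affine subspaces and manifolds}
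\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Khintchine's theorem on simultaneous approximation holds
without monotonicity on every affine subspace of $\RR^d$ of dimension
at least three whose direction is extremal, and on almost every
plane, but on no line. For subspaces of dimension greater than
$d/2+1$ we give a necessary and sufficient condition, the convergence
of an explicit series. The method also gives Khintchine's theorem with
polynomial denominators on curved manifolds of arbitrary codimension,
such as the Veronese varieties in four or more variables. Each
positive result comes with an asymptotic formula for the number of
solutions.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and results}

Let $\psi:\NN\to[0,\infty)$. A point $\by\in\RR^d$ is
\emph{$\psi$-approximable} if $\norm{q\by}<\psi(q)$ for infinitely
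many $q\in\NN$, where $\norm{\cdot}$ is the sup-norm distance to
$\ZZ^d$. Khintchine~\cite{Khi} proved that, for nonincreasing $\psi$,
almost no point is $\psi$-approximable if $\sum\psi(q)^d$ converges,
and almost every point is if it diverges. Duffin and
Schaeffer~\cite{DS} showed that monotonicity is needed when $d=1$, and
Gallagher~\cite{Gal} showed that it is not needed when $d\geq2$.
Gallagher's version is much more flexible. For example, it allows the
denominators to be restricted to any set of integers.

One would like to know which submanifolds $M\subseteq\RR^d$ inherit
these theorems. We say that $M$ is of \emph{Khintchine type} if
Khintchine's dichotomy holds for the volume measure of $M$ and all
nonincreasing $\psi$. We say that it is of \emph{strong Khintchine
type} if the dichotomy holds for all $\psi$.

For affine subspaces the first property is well understood.
Ram\'irez, Simmons and S\"uess~\cite{RSS} deduced its divergence half,
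for coordinate subspaces of dimension at least two, from Gallagher's
theorem. Huang~\cite{Huang} then classified the affine subspaces of
Khintchine type, apart from those of one critical exponent. For the
second property, the known sufficient conditions~\cite{HL,Huang}
concern only the convergence half. Coordinate subspaces are not of
strong Khintchine type: Ram\'irez~\cite{Ram} observed that the
divergence half fails on irrational coordinate hyperplanes, and
Jiang~\cite{Jiang} proved that the convergence half fails on all
proper coordinate subspaces. To our knowledge, no proper affine
subspace has been shown to satisfy both halves.

\begin{remark*}
Nondegenerate manifolds are of Khintchine type, by work of
Beresnevich~\cite{Ber}, Beresnevich--Yang~\cite{BY} and
Beresnevich--Datta~\cite{BD}. These proofs, like the proof of
divergence in~\cite{Huang}, average over all denominators in a long
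range, and so they need monotonicity. Earlier, Dodson, Rynne and
Vickers~\cite{DRV} had obtained an asymptotic count of solutions on
strongly curved manifolds of dimension at least $\frac34(d+5)$.
\end{remark*}

Throughout, $L\subseteq\RR^d$ is an affine subspace of dimension $k$,
with $1\leq k<d$. Let $\pi$ be the orthogonal projection onto the
direction of $L$, that is, onto the linear subspace parallel to $L$.
Writing $|\cdot|$ for the Euclidean norm, put
\[
\tau(L)=\sup\left\{\tau:|\pi\bn|<|\bn|^{-\tau}\text{ for infinitely many }\bn\in\ZZ^d\right\}.
\]
Dirichlet's theorem gives $\tau(L)\geq d/k-1$. When equality holds we
call the direction \emph{extremal}. Almost all directions are
extremal. Our first result says that, for a typical direction,
Gallagher's theorem survives precisely when $k\geq2$.

\begin{theorem}\label{thm:main}\leavevmode
\begin{itemize}
\item[(i)] If $\tau(L)\leq d/3-1$, then $L$ is of strong Khintchine
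type. In particular, this holds whenever $k\geq3$ and the direction of
$L$ is extremal.
\item[(ii)] For almost every two-dimensional linear subspace of
$\RR^d$, $d\geq3$, every translate is of strong Khintchine type.
\item[(iii)] No line is of strong Khintchine type. If a line lies in
no rational affine hyperplane, then there is a function $\psi$ with
$\sum\psi(q)^d=\infty$ such that almost no point of the line is
$\psi$-approximable.
\end{itemize}
\end{theorem}

When the dimension is a little more than half that of the ambient
space, we can give a complete classification. Let
\[
\Sigma(L)=\sum_{\bn\in\ZZ^d\setminus\{\0\}}\frac1{|\bn|^d\,|\pi\bn|}\in(0,\infty].
\]
By Lemma~\ref{lem:series} below, this is finite if $\tau(L)<d$ and
infinite if $\tau(L)>d$.

\begin{theorem}\label{thm:criterion}\leavevmode
\begin{itemize}
\item[(i)] If $k>d/2+1$ and $\Sigma(L)<\infty$, then $L$ is of strong
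Khintchine type.
\item[(ii)] If $\Sigma(L)=\infty$, then $L$ is not of strong
Khintchine type, whatever its dimension.
\end{itemize}
\end{theorem}

For example, when $d\geq5$, the hyperplane
$\{(\bx,\ba\cdot\bx+b):\bx\in\RR^{d-1}\}$ is of strong Khintchine type
if and only if $\sum_{m\in\NN}m^{-d}\norm{m\ba}^{-1}<\infty$.

In all the positive statements we prove the following stronger,
quantitative property.
\begin{enumerate}
\item[\textbf{(Q)}] Let $\psi:\NN\to[0,1/2]$ and
$\bgamma_1,\bgamma_2,\ldots\in\RR^d$ be arbitrary, and put
\[
N(\by,Q)=\#\{q\leq Q:\norm{q\by-\bgamma_q}<\psi(q)\},\qquad
\Psi(Q)=\sum_{q\leq Q}(2\psi(q))^d.
\]
Then for almost every $\by$ on the manifold, $N(\by,Q)$ is bounded if
$\Psi$ is bounded, and $N(\by,Q)\sim\Psi(Q)$ as $Q\to\infty$
otherwise.
\end{enumerate}

Fubini's theorem carries Theorem~\ref{thm:main}(i) over to many curved
manifolds.

\begin{corollary}\label{cor:orbits}
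Let $d\geq4$, and let $G$ be a connected Lie subgroup of
$\mathrm{GL}_d(\RR)$ acting irreducibly on $\RR^d$. If a $G$-orbit
contains a nonempty open subset of a three-dimensional affine
subspace, then every translate of that orbit satisfies
\textup{\textbf{(Q)}}.
\end{corollary}

For $n\geq3$ this applies to $\mathrm{SL}_n(\RR)\subseteq\RR^{n^2}$
and to the manifold of $n\times n$ matrices of any given rank between
$1$ and $n-1$. In rank one, this is a manifold of dimension $2n-1$ in
$\RR^{n^2}$.

For manifolds that are not ruled, we need the denominators to be
somewhat spread out.

\begin{theorem}\label{thm:curved}
Let $r\geq4$ be an integer, and let $M\subseteq\RR^d$ be a $C^\infty$
submanifold whose tangent spaces satisfy $\tau(T_\by M)\leq d/r-1$ for
almost every $\by\in M$. Let $q_1<q_2<\cdots$ be positive integers
with $q_{j+1}-q_j\gg q_j^{1/(r-2)}$. Then \textup{\textbf{(Q)}} holds
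on $M$ for every $\psi$ supported on $\{q_j\}$.
\end{theorem}

The gap condition is satisfied by the squares, and by the positive
values of any integer polynomial of degree at least two.

\begin{remark*}
The hypothesis on $M$ can be checked with two results of Aka,
Breuillard, Rosenzweig and de Saxc\'e~\cite[\S\S3--4]{ABRS}. Let
$(\pi_x)$ be a connected analytic family of linear maps
$\RR^d\to\RR^k$. For a nonzero subspace $W\subseteq\RR^d$ let
$\phi(W)=\max_x\dim\pi_x(W)$. Then, with $\tau$ defined as above,
\begin{equation}\label{eq:abrs}
\tau(\pi_x)\leq\max_W\frac{\dim W}{\phi(W)}-1\quad\text{for almost every }x.
\end{equation}
Moreover, if $\phi$ is invariant under a group of linear maps, then
the maximum is attained at an invariant subspace.

Thus Theorem~\ref{thm:curved} applies to a connected analytic manifold
whose orthogonal projection to each subspace $W$ has dimension at
least $(r/d)\dim W$. An example, with $r=k\geq4$, is the Veronese
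variety parametrized by all nonconstant monomials of degree at most
$e$ in $k$ variables. Indeed, a nonzero $\mathrm{GL}_k(\RR)$-invariant
space $W$ of polynomials without constant term contains
$x_1^i,\dots,x_k^i$ for some $i\geq1$, so $\phi(W)=k$.
\end{remark*}

Two questions are left open. We do not know whether $\Sigma(L)<\infty$
is sufficient for all $k\geq2$. Nor can we remove the gap condition
from Theorem~\ref{thm:curved}.

The proofs follow the classical route of estimating a variance by
Fourier series. In $\RR^d$, two denominators $q,q'$ interact through
the solutions of $q\bn=q'\bm$, and these are controlled by greatest
common divisors. On $L$ they interact whenever $q\pi\bn$ is close to
$q'\pi\bm$. So we must count the pairs $\bn,\bm$ whose projections are
nearly parallel, and we cannot afford to lose even a logarithm. This
is done in Lemma~\ref{lem:tubes}. We show that the integer points in a
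thin tube span fewer than $d/2$ dimensions. A tube with many points
therefore contains a very short vector, and such tubes are rare.
Counting rich lines by the short differences they contain is a
familiar device in incidence geometry; see \cite{SV}.

\section{Proof of Theorem~\ref{thm:main}(i): Directions of low Diophantine type}\label{sec:low}

From now on $\pi:\RR^d\to\RR^k$ is a linear surjection of norm at most
$1$, and $L$ is parametrized by $\by(\bx)=\bb+\pi^{\mathsf T}\bx$.
Thus
\[
\bn\cdot\by(\bx)=\bn\cdot\bb+\pi\bn\cdot\bx.
\]
This normalization changes neither $\tau(L)$ nor the finiteness of
$\Sigma(L)$. A \emph{dyadic} number is an integer power of $2$. Unless
we say otherwise, $H$, $K$ and $t$ are dyadic and at least $1$. We
write $e(\theta)=e^{2\pi i\theta}$.

\subsection*{Integer points in thin tubes}
For a compact symmetric convex body $C\subseteq\RR^d$, let $\mu(C)$ be
the least $\mu$ such that $\mu C$ contains a nonzero integer point.
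The \emph{rank} of $C$ is the dimension of the span of $C\cap\ZZ^d$.
If the rank is at most $\rho$, then
\begin{equation}\label{eq:pack}
\#(aC\cap\ZZ^d)\ll(a/\mu(C))^{\rho}\qquad\text{for }\mu(C)\leq a\leq1.
\end{equation}
Indeed, the translates of $\frac12\mu(C)C$ by these points have
disjoint interiors and lie in $2aC$, and we may compare volumes inside
the span.

Put
\[
Z(K,t)=\{\bn\in\ZZ^d\setminus\{\0\}:|\bn|\leq K,\ |\pi\bn|\leq K/t\}.
\]
We will use the following Diophantine condition, where $c>0$ and
$0<D\leq d$:
\begin{equation}\label{eq:dio}
|\pi\bn|\geq c|\bn|^{1-d/D}\qquad\text{for all }\bn\in\ZZ^d\setminus\{\0\}.
\end{equation}
Note that $\tau(\pi)\leq d/r-1$ if and only if, for every $D<r$,
\eqref{eq:dio} holds with some $c$.

\begin{lemma}\label{lem:balls}\leavevmode
\begin{itemize}
\item[(a)] If \eqref{eq:dio} holds, then $\#Z(K,t)\ll K^dt^{-D}$ for
all real $K,t>0$.
\item[(b)] If $r$ is a positive integer and $\tau(\pi)\leq d/r-1$,
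then $\tau(P\pi)\leq d/r-1$ for almost every linear map
$P:\RR^k\to\RR^r$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Suppose $Z(K,t)$ is nonempty, and let $\mu\leq1$ be the first
minimum of the body $\{|\bv|\leq K,\ |\pi\bv|\leq K/t\}$. By
\eqref{eq:dio}, $\mu K/t\geq c(\mu K)^{1-d/D}$. Hence
$\mu^{-d}\ll K^dt^{-D}$, and we apply \eqref{eq:pack} with $\rho=d$.

(b) Fix $D'<D<r$, and choose $P$ uniformly from a ball. If
$|\pi\bn|>K/(2t)$, then the probability that
$|P\pi\bn|\leq K^{1-d/D'}$ is
\[
\ll\min\{1,(tK^{-d/D'})^r\}\leq(tK^{-d/D'})^D.
\]
Only $O(\log2K)$ values of $t$ have $Z(K,t)\neq\emptyset$. So by (a),
the probability that this happens for some $0<|\bn|\leq K$ is
$\ll K^{d-dD/D'}\log2K$. This is summable over dyadic $K$. Apply the
Borel--Cantelli lemma and let $D'\to r$.
\end{proof}

Given a width $w>0$, we attach to each $\bn\in Z(K,t)$ the \emph{tube}
\[
C(\bn)=\{\bv\in\RR^d:|\bv|\leq K,\ |\pi\bv|\leq K/t,\ \dist(\pi\bv,\RR\pi\bn)\leq w\},
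\]
and we write $\nu_{K,t}(\bn)=\#(C(\bn)\cap\ZZ^d)$.

\begin{lemma}\label{lem:tubes}
Suppose that \eqref{eq:dio} holds with $D>k-1$. Let $\kappa>0$ satisfy
$\kappa(D-2)>d$, and let $w\leq AK^{1-\kappa}$. Then for $H\leq K$,
\[
\sum_{\bn\in Z(H,t)}\nu_{K,t}(\bn)\ll(HK)^{d/2}\,(H/K)^{1/2}\,t^{-D}.
\]
The implied constant depends only on $d$, $D$, $c$, $\kappa$ and $A$.
\end{lemma}

\begin{proof}
For bounded $K$ this follows from Lemma~\ref{lem:balls}(a), so let $K$
be large.

\emph{Step 1: every tube has rank at most $\rho:=(d-1)/2$.} Suppose
that $C(\bn)$ contains $j\geq d/2$ independent integer vectors. Put
$B=K^{\kappa/j}$. Their integer combinations with coefficients in
$[0,B]$ are more than $K^\kappa$ in number and have length at most
$dBK$. Their images under $\pi$ lie within $dBw$ of the line
$\RR\pi\bn$. By the pigeonhole principle along that line, two of them
differ by a vector $\bv\neq\0$ with $|\bv|\ll BK$ and
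$|\pi\bv|\ll BK^{1-\kappa}$. Now \eqref{eq:dio} gives
\[
K^\kappa\ll(BK)^{d/D}\leq K^{(2\kappa+d)/D},
\]
which is false for large $K$.

\emph{Step 2: a short vector lies in few tubes.} For dyadic
$\lambda\leq1$, let $E_\lambda$ be the set of $\bn\in Z(H,t)$ with
$\lambda/2<\mu(C(\bn))\leq\lambda$. These sets partition $Z(H,t)$,
because $\bn\in C(\bn)$. By \eqref{eq:pack},
\begin{equation}\label{eq:rich}
\nu_{K,t}(\bn)\ll\lambda^{-\rho}\qquad\text{for }\bn\in E_\lambda.
\end{equation}
Each $\bn\in E_\lambda$ has a \emph{witness}, meaning a nonzero
integer vector $\bv\in\lambda C(\bn)$.

Suppose $\lambda\leq H/K$. Fix $\bv$, and let $s\geq1$ be the dyadic
number with $\lambda K/(2ts)<|\pi\bv|\leq\lambda K/(ts)$. If $\bv$ is
a witness for $\bn$, then the angle between $\RR\pi\bn$ and
$\RR\pi\bv$ has sine at most
\[
\lambda w/|\pi\bv|\leq2s\cdot wt/K.
\]
The lines in $\RR^k$ with this property can be split into
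$O(s^{k-1})$ classes, so that the angle between two lines of one class
has sine at most $wt/K$. If $\bn,\bn'\in E_\lambda$ give lines of the
same class, then $\dist(\pi\bn',\RR\pi\bn)\leq wH/K$, and so
$\bn'\in(H/K)C(\bn)$. By \eqref{eq:pack}, it follows that $\bv$ is a
witness for $\ll s^{k-1}(H/\lambda K)^\rho$ elements of $E_\lambda$.

\emph{Step 3: summation.} Since $\bv\in Z(\lambda K,ts)$ and $D>k-1$,
Lemma~\ref{lem:balls}(a) gives, for $\lambda\leq H/K$,
\[
\#E_\lambda\ll\Big(\frac H{\lambda K}\Big)^\rho\sum_ss^{k-1}(\lambda K)^d(ts)^{-D}
\ll H^\rho(\lambda K)^{d-\rho}t^{-D}.
\]
For $\lambda>H/K$ we use only \eqref{eq:rich} and the bound for
$\#Z(H,t)$. As $d>2\rho$, we obtain
\[
\sum_{\bn\in Z(H,t)}\nu_{K,t}(\bn)
\ll t^{-D}\Big(H^\rho K^{d-\rho}\sum_{\lambda\leq H/K}\lambda^{d-2\rho}+H^d(K/H)^\rho\Big)
\ll H^d(K/H)^\rho t^{-D}.
\]
This is the stated bound.
\end{proof}

\subsection*{From tubes to counting solutions}
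Let $g(K)=\min\{|\pi\bn|:\bn\in\ZZ^d,\ 0<|\bn|\leq K\}$. For dyadic
$a>0$, let $n(K,a)$ be the number of nonzero integer points in the
body $\{|\bv|\leq K,\ |\pi\bv|\leq a\}$, and let $\mu(K,a)$ be its
first minimum. Suppose $n(K,a)>0$, and let $H\leq K$ be the least
dyadic number with $H\geq\mu(K,a)K$. Then
\begin{equation}\label{eq:minimum}
\mu(K,a)^{-1}\leq2K/H\qquad\text{and}\qquad a\geq g(H)K/H.
\end{equation}

\begin{lemma}\label{lem:series}
We have $\Sigma(L)<\infty$ if and only if $\sum_KK^{-d}/g(K)<\infty$.
\end{lemma}

\begin{proof}
We may assume that $g$ never vanishes. A vector $\bn$ can realize
$g(K)$ only when $K\geq|\bn|$, so the second series is $\ll\Sigma(L)$.
Conversely, \eqref{eq:pack} with $\rho=d$ and \eqref{eq:minimum} give
\[
\sum_{0<|\bn|\leq K}\frac1{|\pi\bn|}\ll\sum_a\frac{n(K,a)}a\ll\sum_{H\leq K}\frac{(K/H)^{d-1}}{g(H)}.
\]
Multiply by $K^{-d}$ and sum over $K$.
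\end{proof}

Put
\[
\sigma=d-\tfrac12,\qquad w(K)=\min\{K^{-\sigma},g(K)\},\qquad
\beta_K=K^{-d/2}\sum_{\substack{0<|\bn|\leq K\\|\pi\bn|\leq1}}|\pi\bn|^{-1/2}.
\]
The estimate that we need, for tubes of width $w=w(K)$, is
\begin{equation}\label{eq:T}
\Big(1+\frac tK\Big)\sum_{\bn\in Z(H,t)}\nu_{K,t}(\bn)\ll K^d\,(H/K)^{1/4}\,t^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:variance}
Suppose that $\Sigma(L)<\infty$ and that one of the following holds:
\begin{itemize}
\item[(a)] \eqref{eq:T} is true for all $t$ and all $H\leq K$;
\item[(b)] \eqref{eq:T} is true for all $t\leq H\leq K$, and
$\sum_K\beta_K^2<\infty$.
\end{itemize}
Then $L$ satisfies \textup{\textbf{(Q)}}.
\end{lemma}

\begin{proof}
\emph{Step 1: smoothing.} Fix $0<\eps<1$, and ignore all $q$ with
$\psi(q)=0$. Let $J=\lceil1/(\eps\psi(q))\rceil$. Selberg's
polynomials \cite[Chapter~1]{Mon} are trigonometric polynomials
$S^\pm$ of degree at most $J$, with means $2\psi(q)\pm1/(J+1)$, such
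that $S^-\leq\mathbf 1_{\{\norm y<\psi(q)\}}\leq S^+$. Put
\[
\chi_q^+(\by)=\prod_iS^+(y_i),\qquad
\chi_q^-(\by)=\chi_q^+(\by)-\sum_i(S^+-S^-)(y_i)\prod_{j\neq i}S^+(y_j).
\]
Then $\chi_q^-\leq\mathbf 1_{\{\norm\by<\psi(q)\}}\leq\chi_q^+$. Both
functions have mean $(1+O(\eps))(2\psi(q))^d$ and $L^1$ norm
$O(\psi(q)^d)$, with constants depending only on $d$.

Let $K(q)$ be the least dyadic number with $K(q)\geq\sqrt d\,J$.
Constants implied by $\ll$ may now depend on $\eps$, so that
$K(q)\asymp1/\psi(q)$. For either sign we can write
\begin{equation}\label{eq:fourier}
\chi_q^\pm(q\by-\bgamma_q)=\sum_{|\bn|\leq K(q)}c_q(\bn)e(q\bn\cdot\by),\qquad|c_q(\bn)|\ll K(q)^{-d}.
\end{equation}

\emph{Step 2: convergence.} Let $W$ be an integrable function on
$\RR^k$ which is positive almost everywhere, and whose Fourier
transform is supported in the unit ball. A dilated product of Fej\'er
kernels will do. Then
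\[
\int W(\bx)\chi_q^+(q\by(\bx)-\bgamma_q)\,d\bx\ll K(q)^{-d}(1+z_q),
\]
where $z_q=\#\{\bn:0<|\bn|\leq K(q),\ q|\pi\bn|\leq1\}$. A given $\bn$
is counted for at most $1/|\pi\bn|$ values of $q$, so
\begin{equation}\label{eq:zq}
\sum_qK(q)^{-d}z_q\leq\Sigma(L).
\end{equation}
This proves \textbf{(Q)} when $\Psi$ is bounded.

\emph{Step 3: reduction to a variance bound.} Let $\Psi$ be unbounded.
The sum of $K(q)^{-d}$ over all $q<K(q)^\sigma$ is at most
$\sum q^{-d/\sigma}<\infty$. The sum over all $q<1/g(K(q))$ is finite
by \eqref{eq:zq}. By Step~2 we may discard both sets of denominators,
and so we assume that
\begin{equation}\label{eq:goodq}
1/q\leq w(K(q)).
\end{equation}
Fix $Q$ and a sign, and put
\[
G(\bx)=\sum_{q\leq Q}\sum_{\bn\neq\0}c_q(\bn)e(q\bn\cdot\by(\bx)),\qquad
\Psi_K=K^{-d}\#\{q\leq Q:K(q)=K\}.
\]
Note that $\sum_K\Psi_K\ll\Psi(Q)$. It is enough to prove
\begin{equation}\label{eq:var}
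\int W|G|^2\ll1+\Psi(Q).
\end{equation}
Indeed, let $Q_j$ be least with $\Psi(Q_j)\geq j^2$. By
\eqref{eq:var}, Chebyshev's inequality and the Borel--Cantelli lemma,
almost every $\bx$ satisfies $|G(\bx)|\leq\eps\Psi(Q)$ for both signs,
for $Q=Q_j$ and all large $j$. Hence
$N(\by(\bx),Q_j)=(1+O(\eps))\Psi(Q_j)$ for large $j$. Since $N$ is
nondecreasing in $Q$ and $\Psi(Q_{j+1})/\Psi(Q_j)\to1$, the same holds
for all large $Q$. Now let $\eps\to0$ along a sequence.

\emph{Step 4: the variance.} Write $G=\sum_tG_t$, where $G_t$ consists
of the terms with $K(q)/(2t)<|\pi\bn|\leq K(q)/t$. Expand
$\int W|G_t|^2$. By symmetry, we need only consider pairs of terms
$(q,\bn)$, $(q',\bm)$ with $K(q)=H\leq K=K(q')$. Such a pair
contributes $O(H^{-d}K^{-d})$, and contributes nothing unless
\[
|q\pi\bn-q'\pi\bm|\leq1.
\]
This inequality has two consequences. First,
$\dist(\pi\bm,\RR\pi\bn)\leq1/q'\leq w(K)$ by \eqref{eq:goodq}, so
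$\bm\in C(\bn)$. Second, once $q$, $\bn$ and $\bm$ are given, there
are at most $1+4t/K$ choices for $q'$. Therefore \eqref{eq:T} gives
\[
\int W|G_t|^2\ll\sum_H\Psi_H\sum_{K\geq H}K^{-d}\Big(1+\frac tK\Big)\sum_{\bn\in Z(H,t)}\nu_{K,t}(\bn)
\ll t^{-1/2}\Psi(Q).
\]
In case (a), the triangle inequality in $L^2(W)$ gives \eqref{eq:var}.

In case (b), we apply the same argument to the terms with
$t\leq K(q)$. The remaining terms have $|\pi\bn|\leq1/2$. For fixed
$K$ and such an $\bn$, only denominators with $|q-q'|\leq1/|\pi\bn|$
interact. Hence
\[
\int W\Big|\sum_{q\leq Q,\ K(q)=K}c_q(\bn)e(q\bn\cdot\by(\bx))\Big|^2d\bx\ll\frac{\Psi_K}{K^d|\pi\bn|}.
\]
The sum of all remaining terms thus has $L^2(W)$ norm
$\ll\sum_K\beta_K\Psi_K^{1/2}$. By the Cauchy--Schwarz inequality,
this is $\ll\Psi(Q)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
The hypothesis forces $k\geq3$. By Lemma~\ref{lem:balls}(b), $L$ is a
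union of parallel three-dimensional affine subspaces which satisfy the
same hypothesis. So by Fubini's theorem we may assume that $k=3$.
Lemma~\ref{lem:series} shows that $\Sigma(L)<\infty$.

Take $\kappa=\sigma+1>d$, and choose $D\in(2,3)$ with $\kappa(D-2)>d$.
Then \eqref{eq:dio} holds and $w(K)\leq K^{1-\kappa}$. By
Lemma~\ref{lem:tubes}, the left side of \eqref{eq:T} is
$\ll K^d(H/K)^{1/2}t^{1-D}$. Now apply Lemma~\ref{lem:variance}(a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:orbits}]
Let $M$ be the orbit, $L$ the three-dimensional subspace, and
$U\subseteq L\cap M$ a nonempty open subset of $L$. For $h\in G$, the
linear map attached to $hL$ is $\pi h^{\mathsf T}$. The function
$\phi$ of this family is invariant under $G^{\mathsf T}$, which acts
irreducibly. So \eqref{eq:abrs} gives $\tau(hL)\leq d/3-1$ for almost
every $h$, and for these $h$ every translate of $hL$ satisfies
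\textbf{(Q)}. The map $G\times U\to M$, $(h,\by)\mapsto h\by$, is a
surjective submersion, so the corollary follows from Fubini's theorem.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}(ii): Typical planes}

Lemma~\ref{lem:tubes} needs $D>2$, which is impossible when $k=2$. We
average over the direction instead.

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Choose $\pi$ uniformly from the linear maps $\RR^d\to\RR^2$ of norm at
most $1$. Almost surely $\tau(\pi)=d/2-1$. Then $\Sigma(L)<\infty$,
and \eqref{eq:dio} holds with $D=3/2$. By Lemma~\ref{lem:variance}(a),
it is enough to show that \eqref{eq:T} holds almost surely. This
condition does not involve the base point $\bb$.

We first count the integer points of $C(\bn)$ on the line $\RR\bn$.
Write $\bn=j\bn_0$ with $j\in\NN$ and $\bn_0$ primitive. Then
$\bn_0\in Z(H/j,t)$, and there are $\ll K/|\bn_0|$ such points. Group
the vectors $\bn_0$ by their dyadic size $R$. By
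Lemma~\ref{lem:balls}(a), and because $d\geq3$, the total is
\begin{equation}\label{eq:collinear}
\ll K\sum_{j\in\NN}\ \sum_{R\leq2H/j}R^{d-1}\Big(\frac H{jtR}\Big)^{3/2}\ll KH^{d-1}t^{-3/2}.
\end{equation}

Let $X(H,K,t)$ be the number of pairs $\bn\in Z(H,t)$,
$\bm\in C(\bn)\cap\ZZ^d$ with $\bm\notin\RR\bn$. Fix independent
integer vectors with $|\bn|\leq H$ and $|\bm|\leq K$. Let $h\bu$ be
the component of $\bm$ orthogonal to $\bn$, where $h>0$ and $|\bu|=1$.
The random vector $(\pi\bn/|\bn|,\pi\bu)$ has a bounded density on a
bounded subset of $\RR^4$. Also
$\dist(\pi\bm,\RR\pi\bn)=h\dist(\pi\bu,\RR\pi\bn)$. So the pair is
counted with probability
\[
\ll\Big(\frac H{t|\bn|}\Big)^2\frac{K^{-\sigma}}h.
\]
Given $\bn$ and $a\geq1$, there are $\ll Ka^{d-1}$ vectors $\bm$ with
$h\leq a$. Moreover $h\geq1/|\bn|\geq1/K$. Hence
$\sum_\bm1/h\ll K^{d-1}+K^2\ll K^{d-1}$. Since
$\sum_\bn|\bn|^{-2}\ll H^{d-2}$, the expectation of $X(H,K,t)$ is
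$\ll H^dK^{-1/2}t^{-2}$.

It follows that $\sum_t\sum_{H\leq K}X(H,K,t)K^{1/4-d}t^{3/2}$ has
finite expectation. So almost surely
$X(H,K,t)\ll K^{d-1/4}t^{-3/2}$ for all $H\leq K$ and all $t$.
Together with \eqref{eq:collinear}, this gives \eqref{eq:T}.
\end{proof}

\section{Proof of Theorem~\ref{thm:criterion}(i): Subspaces of small codimension}

Let $\ell=d-k$. In this section we assume that $\Sigma(L)<\infty$ and
$k>d/2+1$; the latter means $k\geq\ell+3$. We take $\pi$ to be an
orthogonal projection. Here it is the codimension that bounds the rank
of a tube. The new difficulty comes from integer vectors with very
small projection.

\begin{lemma}\label{lem:small}
For $a\leq1$ with $n(K,a)>0$, we have
$n(K,a)\ll K^\ell a+\mu(K,a)^{-\ell}$. Consequently
\begin{equation}\label{eq:small}
\sum_K\beta_K^2<\infty\qquad\text{and}\qquad
\sum_{\substack{0<|\bv|\leq K\\|\pi\bv|\leq1}}\Big(\frac{w(K)}{|\pi\bv|}\Big)^{k-1}\ll1.
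\end{equation}
\end{lemma}

\begin{proof}
Let $C=\{|\bv|\leq K,\ |\pi\bv|\leq a\}$, let $U$ be the span of its
integer points, and let $j=\dim U$. If $j\leq\ell$, use
\eqref{eq:pack}. Suppose that $j>\ell$. Blichfeldt's
inequality~\cite{Bli} says that a $j$-dimensional convex body whose
lattice points span it affinely contains at most
$j!\,\mathrm{vol}/\mathrm{covol}+j$ of them, and here
$j!\,\mathrm{vol}/\mathrm{covol}\geq1$. The lattice $U\cap\ZZ^d$ has
covolume at least $1$. So
\[
n(K,a)\ll\mathrm{vol}(C\cap U)\ll K^\ell a^{j-\ell}\leq K^\ell a.
\]
This proves the first claim.

By that claim and \eqref{eq:minimum},
\[
\beta_K\ll K^{-d/2}\sum_{a\leq1}a^{-1/2}n(K,a)
\ll K^{\ell-d/2}+\sum_{H\leq K}\Big(\frac HK\Big)^{d/2-\ell}\Big(\frac1{H^dg(H)}\Big)^{1/2}.
\]
Since $d/2>\ell$, Lemma~\ref{lem:series} and Young's convolution
inequality show that $(\beta_K)$ is square summable.

Finally, write $w=w(K)$. If $n(K,a)>0$, then $a\geq g(K)\geq w$ and
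$\mu(K,a)\geq g(K)/a\geq w/a$. Also $K^\ell\leq1/w$. Hence
$n(K,a)\ll(a/w)^\ell$. The last sum in \eqref{eq:small} is therefore
$\ll\sum_{a\geq w}(a/w)^{\ell-k+1}\ll1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}(i)]
By Lemmas~\ref{lem:variance}(b) and~\ref{lem:small}, it is enough to
prove \eqref{eq:T} for $t\leq H\leq K$. We may assume that $K$ is
large.

A tube $C(\bn)$ lies within $w=w(K)$ of a linear subspace of dimension
$\ell+1$. So the exterior product of any $\ell+2$ of its vectors has
norm $\ll K^{\ell+1}w\leq K^{\ell+1-\sigma}$. For integer vectors the
product must then vanish. Hence every tube has rank at most
$\rho:=\ell+1$, and $d-2\rho\geq1$.

A box with sides $a_1,\dots,a_d$ contains $\ll\prod(1+a_i)$ integer
points. Thus $\#Z(K',t')\ll K'^dt'^{-k}$ whenever $1\leq t'\leq K'$.
We now run Steps~2 and~3 of the proof of Lemma~\ref{lem:tubes}, with
the present $\rho$, with $D=k$, and with this bound in place of
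Lemma~\ref{lem:balls}(a). The bound applies to $Z(H,t)$. It also
applies to $Z(\lambda K,ts)$ when the witness satisfies
$|\pi\bv|\geq1$. So the $\bn\in E_\lambda$ with $\lambda>H/K$, together
with those having such a witness, contribute
\[
\ll H^d(K/H)^\rho t^{-k}\leq K^{d-1}H/t
\]
to the sum in \eqref{eq:T}.

It remains to consider $\lambda\leq H/K$ and witnesses $\bv$ with
$|\pi\bv|<1$. There are none unless $\lambda K\geq1$, and then there
are $\ll(\lambda K)^\ell$ of them. Put
$\theta_\bv=\lambda w/|\pi\bv|$. If $\bv$ is a witness for $\bn$, then
$\dist(\pi\bn,\RR\pi\bv)\leq\theta_\bv K/t$. So $\bn$ lies in a box
which contains
\[
\ll K^\ell\cdot\frac Kt\cdot\Big(1+\frac{\theta_\bv K}t\Big)^{k-1}\ll\frac{K^{\ell+1}+K^d\theta_\bv^{k-1}}t
\]
integer points. We sum this over $\bv$. We have
$\sum_\bv\theta_\bv^{k-1}\ll\lambda^{k-1}$ by \eqref{eq:small}, and
\[
(\lambda K)^\ell K^{\ell+1}\leq(\lambda K)^{k-1}K^{\ell+1}=\lambda^{k-1}K^d.
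\]
So $\ll\lambda^{d-\rho}K^d/t$ elements of $E_\lambda$ remain. By
\eqref{eq:rich}, their total contribution is
\[
\ll\frac{K^d}t\sum_{\lambda\leq H/K}\lambda^{d-2\rho}\ll K^{d-1}H/t.
\]
Since $t\leq K$, this proves \eqref{eq:T}.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main}(iii) and~\ref{thm:criterion}(ii): Obstructions}

We write $|\bn|_1=\sum|n_i|$, so that
$\norm{q\bn\cdot\by}\leq|\bn|_1\norm{q\by}$ for $\bn\in\ZZ^d$. Two
cases are immediate.

Suppose that $L$ lies in a rational affine hyperplane. By Dirichlet's
theorem, every $\by\in L$ satisfies $\norm{q\by}\ll q^{-1/(d-1)}$
infinitely often. So the convergence half of the dichotomy fails.

Suppose that $L$ lies in no such hyperplane, but $\pi\bn=\0$ for some
integer vector $\bn\neq\0$. Then $\bn\cdot\by$ is equal to an
irrational constant $\alpha$ on $L$. Let $\psi(q)=1/(4|\bn|_1)$ if
$\norm{q\alpha}\geq1/4$, and $\psi(q)=0$ otherwise. Then
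$\sum\psi(q)^d=\infty$, and no point of $L$ is $\psi$-approximable.
This is the obstruction noted in~\cite{Ram}.

For the rest of this section we may therefore assume that
$\pi\bn\neq\0$ for all integer vectors $\bn\neq\0$.

The next construction is modelled on that of Duffin and
Schaeffer~\cite{DS}, who use the quotients $T/n$ of a highly divisible
integer $T$. We use integers close to the quotients $T/(\bn\cdot\ba)$,
where $\ba$ is the direction of the line.

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Let $L=\{\bb+x\ba:x\in\RR\}$. The numbers $\bn\cdot\ba$, for
$\bn\in\ZZ^d$, are distinct. Fix $j\in\NN$. Since $\sum|\bn|_1^{-d}$
diverges, there is a finite set $F_j$ of integer vectors with
$\bn\cdot\ba>0$ such that
\[
\sum_{\bn\in F_j}\big(2^{-j}/|\bn|_1\big)^d\geq1.
\]
Given $\eta>0$, Dirichlet's theorem provides arbitrarily large
integers $T_j$ with
\[
\Big\|\frac{T_j}{\bn\cdot\ba}\Big\|<\eta\quad\text{and}\quad
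\Big\|\frac{T_j\,\bn\cdot\bb}{\bn\cdot\ba}\Big\|<\eta\qquad\text{for all }\bn\in F_j.
\]
Let $q_{j,\bn}$ be the integer nearest to $T_j/(\bn\cdot\ba)$. If
$\eta$ is small enough, then
\begin{equation}\label{eq:line}
\norm{q_{j,\bn}\,\bn\cdot(\bb+x\ba)-T_jx}\leq\eta\,(1+|\bn\cdot\bb|+j\,\bn\cdot\ba)\leq2^{-j}
\qquad\text{for }|x|\leq j.
\end{equation}
Take $T_j$ so large that the $q_{j,\bn}$ are positive, distinct, and
larger than all those chosen at earlier stages. Put
$\psi(q_{j,\bn})=2^{-j}/|\bn|_1$, and $\psi=0$ elsewhere. Then
$\sum\psi(q)^d=\infty$.

If $\bb+x\ba$ is $\psi$-approximable, then \eqref{eq:line} shows that
$\norm{T_jx}\leq2^{1-j}$ for infinitely many $j$. By the
Borel--Cantelli lemma, almost no $x$ has this property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}(ii)]
For dyadic $Q\geq1$, let $\bn_Q$ be a shortest integer vector with
$1/Q\leq|\pi\bn_Q|<2/Q$, whenever there is one. If
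$1/Q\leq g(K)<2/Q$, then $K\geq|\bn_Q|$. So by Lemma~\ref{lem:series},
\[
\sum_QQ|\bn_Q|^{-d}\gg\sum_KK^{-d}/g(K)=\infty.
\]
Some coordinate of $\pi\bn_Q$ has absolute value at least
$1/(\sqrt k\,Q)$. Hence, for $Q>4$, the inequality
\[
\norm{\bn_Q\cdot\by(\bx_0)}\geq\frac1{2\sqrt k\,Q}
\]
holds with $\bx_0$ equal to $\0$ or to one of the standard basis
vectors. We keep only a set of $Q$ for which one and the same $\bx_0$
works and over which $\sum Q|\bn_Q|^{-d}$ still diverges.

For such a $Q$, put $\alpha=\bn_Q\cdot\by(\bx_0)$, and let $A=4k$.
Summing a geometric series gives
\[
\Big|\sum_{AQ<q\leq2AQ}e(q\alpha)\Big|\leq\sqrt k\,Q\leq AQ/4.
\]
Taking real parts, we see that at least one sixth of these $q$ satisfy
$\norm{q\alpha}\geq1/6$. For those $q$ put $\psi(q)=1/(12|\bn_Q|_1)$,
and let $\psi=0$ elsewhere. The ranges $(AQ,2AQ]$ are disjoint, so
$\sum\psi(q)^d=\infty$.

Now suppose that $|\bx-\bx_0|\leq1/(48A)$ and $\psi(q)>0$. Then
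\[
\norm{q\bn_Q\cdot\by(\bx)}\geq\frac16-2AQ\cdot\frac2Q\cdot\frac1{48A}=\frac1{12},
\]
and so $\norm{q\by(\bx)}\geq\psi(q)$. Thus a whole ball in $L$
contains no $\psi$-approximable point.
\end{proof}

\section{Proof of Theorem~\ref{thm:curved}: Curved manifolds}

We apply Lemma~\ref{lem:tubes} to the tangent spaces, on small balls.
The gap condition takes the place of the observation, in Step~4 of
Lemma~\ref{lem:variance}, that $q'$ is almost determined by $q$, $\bn$
and $\bm$. Cutting away a part of the manifold before counting is an
idea of Beresnevich and Yang~\cite{BY}. It was combined with
oscillatory integrals by Schindler, Srivastava and Technau~\cite{SST}.

\begin{proof}[Proof of Theorem~\ref{thm:curved}]
\emph{Step 1: localization.} Work in a chart $f$ defined on an open
ball $U$, with all derivatives bounded. Put
$\pi_\bx\bn=\nabla(\bn\cdot f)(\bx)$. By Lemma~\ref{lem:balls}(b) and
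Fubini's theorem, we may slice $U$ by parallel $r$-dimensional affine
subspaces and assume that $U\subseteq\RR^r$. After rescaling, every
$\pi_\bx$ has norm at most $1/2$.

Since $\sigma+1>d$, we can choose $D\in(r-1,r)$ and $\kappa$ with
\begin{equation}\label{eq:kappa}
\frac d{D-2}<\kappa<\frac{\sigma+1}{r-2}.
\end{equation}
In particular $d/D<\kappa<(\sigma+1)/2$. Let $E\subseteq U$ be a
compact set on which $\pi_\bx$ satisfies \eqref{eq:dio} with a fixed
$c$. Countably many such sets cover almost all of $U$, so it is enough
to treat $E$.

Fix a small constant $\delta>0$. Let $\Omega_K$ be a smooth function
with $\mathbf 1_E\leq\Omega_K\leq1$, supported within
$\delta K^{-\kappa}$ of $E$, whose derivatives of each order $j$ are
$O(K^{\kappa j})$. If $\delta$ is small enough, then
\begin{equation}\label{eq:lower}
|\pi_\bx\bn|\geq\tfrac c2K^{1-d/D}\qquad\text{for }\bx\in\operatorname{supp}\Omega_K,\quad0<|\bn|\leq K.
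\end{equation}

We will use integration by parts in the following form. Let
$R\geq K^{\sigma+1}$. Suppose that $a$ is compactly supported in $U$
and has derivatives of each order $j\geq0$ of size $O(K^{\kappa j})$.
Suppose that all derivatives of $\Phi$ are $O(R)$, and that
$|\nabla\Phi|\gg RK^{-\kappa}$ on the support of $a$. Each integration
by parts along $\nabla\Phi/|\nabla\Phi|^2$ gains a factor
$K^{2\kappa}/R$. Since $2\kappa<\sigma+1$, this is at most a fixed
negative power of $R$, and so
\begin{equation}\label{eq:ibp}
\int a\,e(\Phi)\ll R^{-4}.
\end{equation}

\emph{Step 2: convergence.} We use \eqref{eq:fourier} again. Suppose
that $\sum\psi(q)^d<\infty$. We may enlarge $\psi(q)$, for large $q$,
to at least a large multiple of $q^{-1/\sigma}$, and so assume that
$q\geq K(q)^\sigma$. Then \eqref{eq:lower} and \eqref{eq:ibp}, with
$R=qK(q)$, give
\[
\int\Omega_{K(q)}(\bx)\,\chi_q^+(qf(\bx)-\bgamma_q)\,d\bx\ll K(q)^{-d}+q^{-4}.
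\]
This proves the convergence half, without any gap condition.

In the divergent case we can therefore discard all $q<K(q)^\sigma$.
Define $G$ and $\Psi_K$ as in Step~3 of Lemma~\ref{lem:variance}, with
$f(\bx)$ in place of $\by(\bx)$. As explained there, it is enough to
prove that $\int_E|G|^2\ll1+\Psi(Q)$.

\emph{Step 3: removing the pairs that do not interact.} Take a smooth
$\varphi\geq0$ supported in $[1/4,1]$ with $\sum_t\varphi(tu)=1$ for
$0<u\leq1/2$. For each $t$ put
\[
a_{K,\bn}(\bx)=\Omega_K(\bx)\,\varphi\Big(\frac{t|\pi_\bx\bn|}K\Big),\qquad
G_t=\sum_{q\leq Q}\sum_{\bn\neq\0}a_{K(q),\bn}\,c_q(\bn)\,e(q\bn\cdot f).
\]
Then $G=\sum_tG_t$ on $E$. By \eqref{eq:lower}, $a_{K,\bn}$ vanishes
unless $t\leq(2/c)K^{d/D}$. Hence its derivatives of order $j$ are
$O(K^{\kappa j})$. We will show that
\begin{equation}\label{eq:curvedvar}
\int|G_t|^2\ll t^{-1}(1+\Psi(Q)),
\end{equation}
which suffices by the triangle inequality.

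Expand the square, and consider terms $(q,\bn)$, $(q',\bm)$ with
$K(q)=H\leq K=K(q')$. The amplitude is $a_{H,\bn}a_{K,\bm}$ and the
phase is $\Phi=(q\bn-q'\bm)\cdot f$. Put
$R=\max\{qH,q'K\}\geq K^{\sigma+1}$.

If $qH<K^{\sigma+1}/8$, then on the support of the amplitude
\[
|\nabla\Phi|\geq\frac{q'K}{4t}-\frac{qH}t\geq\frac R{8t}\gg RK^{-\kappa},
\]
so \eqref{eq:ibp} applies.

For the other terms, let $\bu$ and $\bu'$ be the unit vectors along
$\pi_\bx\bn$ and $\pi_\bx\bm$. On the support of the amplitude their
derivatives of order $j$ are $O(t^j)$. Put
$b(\bx)=\varphi_0(t^{-1}K^\kappa\,\bu\wedge\bu')$, where
$0\leq\varphi_0\leq1$ is smooth, equals $1$ on the unit ball, and
vanishes outside the ball of radius $2$. The derivatives of $b$ of
order $j$ are $O(K^{\kappa j})$. Where $b\neq1$ we have
\[
|\nabla\Phi|\geq\frac R{4t}\,|\bu\wedge\bu'|\geq\frac14RK^{-\kappa}.
\]
So \eqref{eq:ibp} applies to the part of the integral weighted by
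$1-b$.

For every nonzero term we have $R\geq\max\{q,q'\}$ and $R\gg t$. So
all the parts estimated by \eqref{eq:ibp} contribute
$\ll t^{-1}\sum_{q,q'}\max\{q,q'\}^{-3}\ll t^{-1}$. What is left is
$\ll\sum_{H\leq K}I(H,K)$, where
\[
I(H,K)=\sum_{\substack{0<|\bn|\leq H\\0<|\bm|\leq K}}\int a_{H,\bn}\,a_{K,\bm}\,b\;|F_\bn(\bn\cdot f)|\,|F'_\bm(\bm\cdot f)|
\]
and
\[
F_\bn(\theta)=\sum_{\substack{q\leq Q,\ K(q)=H\\qH\geq K^{\sigma+1}/8}}c_q(\bn)e(q\theta),\qquad
F'_\bm(\theta)=\sum_{q'\leq Q,\ K(q')=K}c_{q'}(\bm)e(q'\theta).
\]

\emph{Step 4: the pairs that interact.} Cover the support of
$\Omega_K$ by boundedly overlapping balls $B$ of radius
$2\delta K^{-\kappa}$ centred in $E$. Fix such a ball, and let $\pi$
be the map $\pi_\bx$ at its centre. Suppose that the integrand
belonging to $(\bn,\bm)$ is nonzero somewhere on $B$. Since $\delta$
is small and $t\leq(2/c)K^\kappa$, we have
\[
\frac H{8t}\leq|\pi\bn|\leq\frac{2H}t,\qquad\frac K{8t}\leq|\pi\bm|\leq\frac{2K}t,\qquad
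\dist(\pi\bm,\RR\pi\bn)\ll K^{1-\kappa}.
\]
By \eqref{eq:kappa} we may apply Lemma~\ref{lem:tubes}, with $2H$ and
$2K$. So the number of such pairs is
\begin{equation}\label{eq:pairs}
\ll(HK)^{d/2}(H/K)^{1/2}t^{-D}.
\end{equation}

By the gap condition and \eqref{eq:kappa}, the frequencies of $F_\bn$
are $\Delta$-separated, where
\[
\Delta\gg(K^{\sigma+1}/H)^{1/(r-2)}\geq K^\kappa/H.
\]
The mean value theorem for exponential sums \cite[Chapter~7]{Mon}
gives, for every interval $J$,
\[
\int_J|F_\bn|^2\ll(|J|+\Delta^{-1})\sum_q|c_q(\bn)|^2\ll(|J|+HK^{-\kappa})\,H^{-d}\Psi_H.
\]
Along each chord of $B$ parallel to $\pi\bn$, the function
$\bn\cdot f$ has derivative $\asymp H/t$. It therefore runs
monotonically over an interval of length $\ll HK^{-\kappa}$.
Integrating over the chords, we get
\[
\int_B|F_\bn(\bn\cdot f)|^2\ll t\,|B|\,H^{-d}\Psi_H,
\]
where $|B|$ is the volume of $B$. Since $q'\geq K^\sigma$, the same
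bound holds for $F'_\bm$, with $K$ in place of $H$.

We now apply the Cauchy--Schwarz inequality on each ball, use
\eqref{eq:pairs}, and sum over the balls. This gives
\[
I(H,K)\ll t^{1-D}(H/K)^{1/2}(\Psi_H\Psi_K)^{1/2}.
\]
The sum over $H\leq K$ is $\ll t^{1-D}\sum_K\Psi_K\ll t^{-1}\Psi(Q)$.
This proves \eqref{eq:curvedvar}, and with it the theorem.
\end{proof}

\end{document}
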